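\documentclass[11pt,letterpaper]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ix}{\operatorname{ix}}
\newcommand{\hs}{\hat\sigma}

\title{Deterministic Undirected Single-Source Shortest Paths\\ in $m\cdot 2^{O(\log^* n)}$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider single-source shortest paths in undirected graphs with non-negative real weights, in the comparison-addition model. The $O(m\sqrt{\log n\log\log n})$ algorithm of \cite{DMSY23} was derandomized by \cite{Yan}, and all known deterministic bounds still carry a factor of at least $\sqrt{\log n}$ on sparse graphs. With randomization, $O(m+n\log\log\log n)$ expected time was recently achieved \cite{GH}.

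We give a deterministic algorithm that runs in $m\cdot2^{O(\log^* n)}$ time. For every fixed $r$, it can also be made to run in $O(m+n\log^{(r)}n)$ time, where $\log^{(r)}$ is the $r$-fold logarithm. The main idea is to avoid ranking the length scales of the graph in advance. When the search arrives at a part of the graph, either the rank of its scale is not needed, or the search itself reveals this rank in constant time.
\end{abstract}

\section{Introduction}

In the single-source shortest path problem, the input is a graph with $n$ vertices, $m$ edges, non-negative real weights and a source $s$, and the output is the distance from $s$ to each vertex. We study connected undirected graphs whose weights can only be added and compared.

Dijkstra's algorithm takes $O(m+n\log n)$ time \cite{Dij,FT}. On sparse graphs, this was first improved by \cite{DMSY23}, with a randomized $O(m\sqrt{\log n\log\log n})$ algorithm, and \cite{Yan} obtained the same bound deterministically. The $\log\log n$ factor was later reduced, with randomization in \cite{KR} and without it in \cite{GZ}, where the time is $O(n\sqrt{\log n}(\log\log n)^{1/4})$ for $m=O(n)$. The fastest algorithm we know of is the Las Vegas algorithm of \cite{GH}, which takes $O(m+n\log\log\log n)$ expected time.

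We show that neither the randomness nor the triple logarithm is necessary. Let $\log^{(r)}$ denote the $r$-fold base-$2$ logarithm, and let $\log^*n$ be the least $r$ with $\log^{(r)}n\le1$.

\begin{theorem}\label{thm:main}
There is a deterministic comparison-addition algorithm that, given a connected undirected graph with non-negative weights and an integer $1\le r\le\log^*n$, computes single-source shortest paths in $2^{O(r)}(m+n\log^{(r)}n)$ time.
\end{theorem}

\begin{corollary}
Undirected single-source shortest paths can be computed deterministically in $m\cdot 2^{O(\log^*n)}$ time, and in $O(m+n\log^{(r)}n)$ time for every fixed $r$. In particular, the time is linear if $m\ge n\log^{(r)}n$ for some fixed $r$.
\end{corollary}

The case $r=3$ matches the bound of \cite{GH} without randomness, and $r=4$ already improves it on sparse graphs. We do not reach linear time for $m=O(n)$, which remains open. Our recursion has $O(r)$ levels, and each level enlarges the total instance size by a constant factor.

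The idea is as follows. We select a few vertices as centers, and compute the distance from each vertex to its nearest center. We cover the graph by connected \emph{cells}, in each of which this distance is within a constant factor of some \emph{scale} $\sigma$. As the search radius grows, a cell needs attention only once per $\Theta(\sigma)$ units of distance. The work inside it is a shortest path problem with much smaller parameters, which we solve recursively.

The difficulty is scheduling the cells. To put a cell on a common clock, we need the position of $\sigma$ in a sorted list of scales, and a small cell cannot pay for a binary search. So we wait until the search is about to reach one of the centers of the cell. If all its other centers are also about to be reached, then two passes over the cell suffice, and the position is never needed. Otherwise, our best estimate for some center is $\Theta(\sigma)$ ahead of the search. That center can afford to maintain a countdown, and the state of the countdown gives us the position.

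Several ingredients come from earlier work. Attaching vertices to their nearest centers is from \cite{DMSY23}. Batching the search by components of light edges goes back to \cite{Tho,PR}. The closest work is \cite{GH}. It already takes centers from a minimum spanning tree, computes an auxiliary distance to them using bounds from tree paths, and covers the graph by overlapping shells of that distance. It then narrows down the scales by random sampling and finishes by binary search, which is one source of its third logarithm. Our contributions are the recursion on window queries (Section~\ref{sec:window}) and the discovery of scales during the search (Section~\ref{sec:schedule}).

\subsection{Other Related Works}

\paragraph{Restricted Weights.} For integer weights on a word RAM, the undirected problem has a linear-time algorithm \cite{Tho}. For real weights whose ratios are at most $W$, \cite{PR} gives $O(m\alpha(m,n)+\min\{n\log n,n\log\log W\})$ time.

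\paragraph{Directed Graphs.} The first improvement on Dijkstra's algorithm for sparse directed graphs takes $O(m\log^{2/3}n)$ time \cite{DMMSY25}. It was followed by $O(m\sqrt{\log n}+\sqrt{mn\log n\log\log n})$ \cite{DMSY26}, and the bound of \cite{GZ} also holds for directed graphs. Our method relies on the symmetry of distances.

\section{Preliminaries}

We contract zero-weight edges and remove loops and redundant parallel edges, so all graphs are simple with positive weights. Let $l(u,v)$ be the weight of an edge and $\dist(u,v)$ the distance between two vertices. From now on, $n_0$ is the number of input vertices, while $n$ and $m$ refer to the current subproblem. We fix $r$ and set $\gamma=\max\{\gamma_0,\lceil\log^{(r)}n_0\rceil\}$. Here $\gamma_0$ is a large absolute constant, on which only the final time bound depends.

\paragraph{Comparison-Addition Model.} Adding or comparing two reals takes unit time, as do ordinary RAM operations on $O(\log n_0)$-bit integers. We multiply a real by an integer $j$ with $O(\log j)$ additions. We also use subtraction (as in \cite{PR}) and division by constant powers of two. For this, we store a number as a formal expression $(a-b)/2^e$, where $a$ and $b$ are sums of weights. The exponent $e$ grows by $O(1)$ per level of recursion. So the simulation multiplies the total time by $O(r)$, which Theorem~\ref{thm:main} absorbs. At the end, we find a shortest path tree by comparisons and recompute the distances as plain sums.

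\paragraph{Standard Tools.} A Fibonacci heap with $j$ elements supports insertion and decrease-key in $O(1)$ amortized time, and deletion in $O(\log j)$ amortized time \cite{FT}. A minimum spanning tree can be found in $O(m\cdot i)$ time for any $i\ge1$ with $\log^{(i)}n\le m/n$ \cite{FT}. By padding with dummy edges, this is $O(r(m+\gamma n))$. We also use linear-time selection \cite{BFPRT}, and constant-time lowest common ancestor queries after linear preprocessing \cite{HT}.

\section{Answering Window Queries}\label{sec:window}

Our recursion works on the following online problem. An \emph{instance} consists of a graph $H$ and a length $\Delta>0$. A \emph{query} consists of a \emph{window} $[\tau,\tau+\Delta)$ and a non-empty list of \emph{offers} $(u,x)$, where $u$ is a vertex and $x$ lies in the window. From one query to the next, $\tau$ increases by at least $\Delta$. Let
\[
d(v)=\min\{x+\dist(u,v): (u,x)\text{ is an offer of the current or an earlier query}\}.
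\]
A pair $(v,y)$ is \emph{valid} if $y\ge d(v)$. Since $d$ only decreases, valid pairs stay valid. A path is \emph{tight} if $d$ increases along each of its edges by the weight of that edge. An \emph{oracle} answers each query by reporting pairs, such that:
\begin{enumerate}[label=(W\arabic*),nosep]
\item Each reported pair $(v,y)$ is valid and has $y<\tau+\Delta$.
\item If $d(v)<\tau+\Delta$ is attained by an offer of the current query, then $(v,d(v))$ is reported.
\item Over all queries, each vertex is reported at most once.
\end{enumerate}
The shortest path problem is one query with $\tau=0$, the offer $(s,0)$, and $\Delta$ equal to twice the total weight.

\paragraph{Delegation.} Suppose that an oracle for a subgraph of $H$ is given only valid offers. Then its own distance function is at least $d$, so its reports are valid. Suppose also that its current query contains $(v,d(v))$, and that $P$ is a tight path from $v$ in the subgraph whose $d$-values lie in the window. Then the two distance functions agree on $P$, so it reports $(u,d(u))$ for every $u$ on $P$. We use this fact throughout.

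It allows us to assume that $H$ is connected and has no edge heavier than $\Delta$. We may also assume that $\tau$ increases by at least $64\Delta$, by sending the queries cyclically to $64$ copies of the instance. Finally, (W3) and the bound $y<\tau+\Delta$ can be enforced by filtering the output. We keep the least value for each vertex, and we drop values beyond the window and vertices reported before. The latter have $d(v)<\tau$, so (W2) does not ask for them.

\paragraph{Reductions.} The \emph{size} of an instance is $N=m+\gamma n+q$, where $q$ is the total number of offers. An instance \emph{reduces} to a family of instances if its oracle can be implemented in $O(rN)$ total time, plus the time of oracles for members of the family of total size $O(N)$.

An instance is \emph{$B$-small} if each component of $H$ has at most $B$ vertices. It has \emph{type $(S,B)$} if this holds for the subgraph of edges lighter than $\Delta/2^S$. Increasing $S$ or $B$ only weakens these conditions. The \emph{threshold} of an instance of type $(S,B)$ is the least edge weight $\delta$ with $2^S\delta\ge\Delta$, or $\Delta$ if there is none. Binary search with median selection finds it in $O(m+S\log m)$ time.

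\begin{lemma}\label{lem:small}
A $\gamma$-small instance has an oracle with total time $O(N)$.
\end{lemma}
\begin{proof}
In each component, run Dijkstra's algorithm from the offers. Ignore values beyond the window, and ignore vertices extracted in earlier queries, which have $d(v)<\tau$. Each vertex is extracted at most once overall, at cost $O(\log\gamma)$.
\end{proof}

\begin{lemma}\label{lem:slice}
An instance of type $(S,B)$ with $S=O(\gamma)$ reduces to $B$-small instances.
\end{lemma}
\begin{proof}
Let $\delta$ be the threshold. We keep an oracle with window length $\delta$ for the subgraph of edges lighter than $\delta$. Given a query, we put its vertices into a priority queue, keyed by their least offers. A vertex that has ever been extracted is never inserted again.

In each round, let $a$ be the least key. We extract all vertices with keys in $[a,a+\delta)$ and pass them to the inner oracle with this window. For each report $(u,y)$ and each edge $(u,v)$ with $a+\delta\le y+l(u,v)<\tau+\Delta$, we insert $v$ or decrease its key accordingly. When the queue is empty, we output all reports.

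Consider a tight path from a current offer that stays in the window. Suppose one of its vertices $v$ is extracted with key $d(v)$. The subsequent vertices with $d<a+\delta$ are joined by edges lighter than $\delta$, so they are reported exactly. The next vertex has $d\ge a+\delta$. It cannot have been extracted, so it receives its exact key. By induction, (W2) holds.

We implement the queue by Fibonacci heaps, opening a new heap after every $2^S$ insertions. A query with $n'$ insertions has at most $\min\{2^S,n'\}$ rounds and $1+n'/2^S$ heaps. So inspecting all heaps in all rounds costs $O(n')$. Each extraction costs $O(S+1)$, and the total is $O(N)$.
\end{proof}

The next theorem is the main step. It is proved in Sections~\ref{sec:centers}--\ref{sec:schedule}.

\begin{theorem}\label{thm:reduce}
Consider a connected instance with $n\ge2$ vertices.
\begin{enumerate}[label=(\alph*),nosep]
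\item It reduces to instances of type $(O(\log n),O(\log^2n))$.
\item If it has type $(S,B)$ with $S\ge4$ and $n\ge S^3$, it reduces to instances of types $(O(\log S),S^2)$ and $(O(1),B)$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By part (b) and Lemma~\ref{lem:slice}, type $(S,B)$ with $S\ge4$ reduces to type $(O(\log S),S^2)$ and $\max\{B,S^3\}$-small instances. Applying this twice to type $(z,z)$ gives type $(O(\log\log z),O(\log^2z))$ and $O(z^3)$-small instances. We apply part (a) to the small ones. Now all instances have type $(z',z')$ with $z'=O(\log^2z)$. If $z\ge\gamma_0$, repeating the whole procedure gives $z''\le\log z$.

The input has type $(n_0,n_0)$. So after $O(r)$ levels of reductions, all instances have type $(\gamma,\gamma)$, and Lemmas~\ref{lem:slice} and~\ref{lem:small} finish them. Each level multiplies the total size by a constant. The time is therefore $2^{O(r)}(m+\gamma n_0)$.
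\end{proof}

We prove both parts of Theorem~\ref{thm:reduce} together, with the following parameters.
\begin{itemize}[nosep]
\item In case (a), let $S=\lambda=\max\{4,\lceil\log n\rceil\}$ and $B=1$, and let $\delta$ be the least edge weight.
\item In case (b), let $\lambda=\lceil2\log S\rceil$, and let $\delta$ be the threshold.
\end{itemize}
Let $k=S^2$. In both cases $\lambda\le k\le2^\lambda$, $k=O(n)$ and $\delta\le\Delta$, and the edges lighter than $\delta$ form components with at most $B$ vertices. It suffices to reduce to instances of types $(O(\lambda),k)$ and $(O(1),B)$. We call such instances \emph{easier}.

\section{Computing Distances to the Centers}\label{sec:centers}

\paragraph{Centers.} Root a minimum spanning tree $T$ and process it bottom-up. Whenever the remaining subtree of a vertex has at least $k$ vertices, make this vertex a center and cut off its subtree. Make the root a center too. The set $R$ of centers has size $O(n/k)$, and each component of $T-R$ has fewer than $k$ vertices. Let $b(v)$ be a center nearest to $v$, and let $h(v)=\dist(v,b(v))$.

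\begin{lemma}\label{lem:h}
All $h(v)$ and $b(v)$ can be computed in $O(rN)$ time, plus the time for easier instances of total size $O(N)$.
\end{lemma}

We start from rough bounds. Contract $R$ in $T$, take a minimum spanning tree, and undo the contraction. This gives a forest rooted at the centers, in which the path from $v$ to its root has fewer than $k$ edges. Let $\bar h(v)$ be the length of this path and $\rho(v)$ its largest weight, both $0$ for a center. By the minimax property of minimum spanning trees, every path from $v$ to $R$ in $H$ has an edge of weight at least $\rho(v)$. Hence
\[
\rho(v)\le h(v)\le\bar h(v)\le k\rho(v).
\]
A component of the edges lighter than $x$ is connected in $T$. So if it has at least $k$ vertices, it contains a center, and all its vertices have $\rho<x$. This gives:
\begin{equation}\label{eq:far}
\parbox{0.85\textwidth}{In a subgraph whose vertices all have $\bar h\ge x$, the edges lighter than $x/k$ form components with fewer than $k$ vertices.}
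\end{equation}

Write $u\to v$ if $(u,v)$ is an edge and $\rho(u)\le\bar h(v)$. Every edge of a shortest path from $R$ has this form. The \emph{range} of a set $X\subseteq V\setminus R$ is the interval $I(X)=[\min_X\rho,\max_X\bar h]$, and its \emph{ratio} is the ratio of the endpoints.

Delete each forest edge that is heavier than $\bar h$ at its parent end. This splits $V\setminus R$ into trees, which we call \emph{atoms}. At the top of an atom we have $\bar h<2\rho$. Going down one edge in an atom at most doubles $\bar h$ and does not decrease $\rho$. So an atom $X$ has ratio at most $2^{|X|}$.

\begin{lemma}\label{lem:groups}
In $O(m)$ time we can partition $V\setminus R$ into groups $X$, each of ratio at most $2^{|X|}$, with the following properties. Call $X$ \emph{heavy} if $|X|\ge\lambda$ and \emph{light} otherwise. Each heavy group is an atom or has fewer than $2\lambda$ vertices. The light groups are ordered so that every $u\to v$ between two of them goes forward.
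\end{lemma}
\begin{proof}
We adapt path-based depth-first search \cite{Gab}. Keep a stack of groups, and push a new atom whenever it is empty. Repeatedly perform the first applicable step.
\begin{enumerate}[nosep]
\item If the top group is heavy, pop it.
\item If the ranges of the top two groups intersect, merge the groups.
\item If some $u\to v$ with $v$ in the top group is unexamined, examine it: if $u$ lies in an atom that was never pushed, push that atom.
\item Otherwise, pop the top group.
\end{enumerate}
Only light groups with intersecting ranges are merged, which gives the bounds on sizes and ratios. The range of a newly pushed atom intersects or lies below that of the previous top group. So whenever step 3 is reached, the ranges on the stack are disjoint and decrease toward the top. Since $\rho(u)\le\bar h(v)$, the vertex $u$ in step 3 cannot lie deeper in the stack than $v$. It is therefore popped no later than $v$, and we order the light groups as they are popped.
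\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:h}]
We cut $[0,\infty)$ into \emph{slabs} $[\theta_j,\theta_{j+1})$, where $\theta_0=0$, $\theta_1=\delta$, and the last slab is unbounded. Slab $j$ is \emph{narrow} if $j=0$ or $\theta_{j+1}=2^\lambda\theta_j$.

In case (b), we set $\theta_{j+1}=2^\lambda\theta_j$ until we exceed $k\Delta$, which gives $O(S)$ slabs. In case (a), we sort the ranges of the at most $n/\lambda$ heavy groups. We set $\theta_{j+1}=\max\{2^\lambda\theta_j,x_j\}$, where $x_j$ is the least point $\ge\theta_j$ in one of these ranges, and stop when there is none. A heavy group $X$ meets $O(|X|/\lambda)$ slabs, and, apart from the first and last slab, one of any two consecutive slabs meets a heavy range. So there are $O(n/\lambda)$ slabs. In both cases the construction takes $O(n)$ time, and heavy ranges meet only narrow slabs.

Let $\ix(x)$ be the index of the slab containing $x$. We give each vertex an integer $a(v)$. For a center, $a(v)=0$. In a heavy group, $a(v)=\ix(\bar h(v))$. This takes one binary search per group, at cost $O(\lambda)$, and $O(1)$ time per vertex: we walk along the tree of an atom, and any other heavy group meets at most three slabs. We then go through the light groups $X$ in order, and give all vertices of $X$ the value
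\[
\min\{M,\ix(\max I(X))\},\qquad\text{where } M=\max\bigl(\{0\}\cup\{a(u):u\notin X,\ u\to v\in X\}\bigr).
\]
An interval of ratio at most $2^\lambda$ meets at most two slabs, so $a(u)\le\ix(\rho(u))+1$ for all $u$. Hence $M\le\ix(\max I(X))+1$, and one comparison evaluates the minimum.

For the analysis, define the \emph{stage} of $v$ as $\min\{a(v),\ix(h(v))\}$. It equals $a(v)-1$ or $a(v)$. It does not decrease along an edge $u\to v$ of a shortest path from $R$. This is clear if $v$ is in a heavy group, where the stage is $\ix(h(v))$, or if $u$ and $v$ are in the same light group. Otherwise $v$ is in a light group $X\not\ni u$, and the stage of $u$ is at most both $M$ and $\ix(h(v))\le\ix(\max I(X))$.

The algorithm keeps upper bounds on $h$, starting with $0$ at the centers and relaxing their edges. To \emph{process} a vertex set with a window, we make one query to a new oracle for its induced subgraph, offering the current bounds that lie in the window. We update the bounds from the reports and relax all edges at the reported vertices. Let $V_j=\{v\notin R:a(v)\in\{j,j+1\}\}$. For $j=0,1,\dots$, we do the following.
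\begin{enumerate}[nosep]
\item If slab $j$ is narrow, process $\{v\in V_j:\bar h(v)\ge\theta_j\}$ with window $[0,\theta_{j+1})$.
\item Process each light group in $V_j$, in order, with window $[0,2\max\bar h)$.
\end{enumerate}
Assign a non-center $v$ of stage $j$ to step 1 if slab $j$ is narrow and contains $h(v)$. Otherwise $v$ is in a light group, and we assign it to that group's call in step 2. Along a shortest path, the assigned calls occur in the order of execution. Indeed, stages do not decrease. Within the stage of a narrow slab, the vertices assigned to step 2 have $h\ge\theta_{j+1}$, so they come last. Within step 2, Lemma~\ref{lem:groups} applies. By delegation and induction, each vertex has its exact value after its call. We then find $b$ by following tight edges.

Each vertex takes part in at most four calls. In step 1, the type is $(0,B)$ for $j=0$, and $(2\lambda,k)$ for $j\ge1$ by \eqref{eq:far}. The instances in step 2 are $k$-small.
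\end{proof}

\paragraph{Removing Far Vertices.} We send the offers at vertices with $h\ge2\Delta$ to an oracle for the subgraph induced by $h\ge\Delta$. It has type $(\lambda,k)$ by \eqref{eq:far}. We handle the other offers in the subgraph induced by $h\le3\Delta$. In both cases, paths shorter than $\Delta$ from the offer stay in the subgraph.

From now on, $H$ is the second subgraph, which may be disconnected. It contains the shortest paths from its vertices to their centers. Define
\[
g(v)=\max\{h(v),\delta\}.
\]
Then $\dist(v,b(v))\le g(v)\le3\Delta$, and $|g(u)-g(v)|\le l(u,v)$ for every edge.

\section{Cells and Timers}\label{sec:cells}

\subsection{Cells}

Let $K=2^{10}$. A \emph{region} is a component of the edges with $l(u,v)\le K^4\min\{g(u),g(v)\}$. If $g_0$ is the least value of $g$ in a region, its \emph{scales} are the numbers $2^jg_0$ for $j\ge0$. The scale of a vertex $v$ is the scale $\sigma$ of its region with $\sigma\le g(v)<2\sigma$. Since $g$ changes by at most a constant factor along each edge defining a region, a traversal finds all these scales in linear time.

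For a scale $\sigma$ of a region, take the vertices of the region with $\sigma/K^2\le g<K^2\sigma$, and the edges of weight at most $K^2\sigma$ between them. A component $Q$ of this graph that contains a vertex of scale $\sigma$ is a \emph{cell}. We write $\sigma_Q=\sigma$, and call $Q$ the \emph{home} of its vertices of scale $\sigma$. Note that $\delta\le\sigma_Q\le3\Delta$. Each vertex has one home and lies in $O(1)$ cells. By the definition of regions,
\begin{equation}\label{eq:inside}
u\in Q,\quad l(u,y)\le K^2\sigma_Q,\quad \sigma_Q/K^2\le g(y)<K^2\sigma_Q\quad\Longrightarrow\quad (u,y)\text{ is an edge of }Q.
\end{equation}

Each cell $Q$ gets $32K^3$ oracles with window length $2K^3\sigma_Q$. These instances are easier. If $\sigma_Q>K^2\delta$, then $h\ge\sigma_Q/K^2$ on $Q$, and the type is $(\lambda+O(1),k)$ by \eqref{eq:far}. Otherwise the type is $(O(1),B)$.

Write $Q\prec Q'$ if $\sigma_{Q'}\ge K\sigma_Q$ and some edge $(u,y)$ with $u\in Q$ and $y\in Q'$ has weight at most $K\sigma_{Q'}$. We call $Q$ a \emph{lower neighbor} of $Q'$, $Q'$ an \emph{upper neighbor} of $Q$, and every such $u$ a \emph{contact} between them. The transitive closure of $\prec$ is called \emph{below}. There are $O(m)$ triples $(Q,Q',u)$, and we list them in linear time.

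Let $Q^+$ consist of $Q$ and its contacts with its lower neighbors. The \emph{centers of $Q$} are the vertices $b(u)$ for $u\in Q^+$. Thus neighboring cells share the center of each contact. The set $Q^+$ is connected by edges of weight at most $K^2\sigma_Q$, and $g<K^2\sigma_Q$ on it. So the centers of the two ends of such an edge are within distance $3K^2\sigma_Q$, and
\begin{equation}\label{eq:spread}
\text{any two centers of $Q$ are within distance }4K^2|Q|\sigma_Q.
\end{equation}

\subsection{Stations}

A center can afford a countdown through $O(S)$ scales. In case (b) this covers all scales. In case (a), nearby centers have to share their countdowns.

A \emph{station} is a set of centers together with a \emph{ladder}, which is a list of $O(S)$ positive numbers, each exactly twice the previous one. All ladders are contiguous parts of one sorted list $\Sigma$, in which each number is at least twice the previous one.

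\begin{lemma}\label{lem:stations}
In $O(N)$ time, we can construct $\Sigma$ and $O(|R|)$ stations, mark some cells as \emph{remote}, and assign to each cell $Q$ a number $\beta_Q\in\Sigma$ and stations $Y(Q,u)\ni b(u)$ for $u\in Q^+$, such that:
\begin{enumerate}[label=(L\arabic*),nosep]
\item $\beta_Q\le\sigma_Q/K^2$, and $\beta_Q\le\beta_{Q'}$ whenever $Q\prec Q'$.
\item Any two centers in $Y(Q,u)$ are within distance $\beta_Q$. Its ladder contains $\beta_Q$, and reaches at least $K^2\sigma_Q$ if $Q$ is not remote.
\item If $Q$ is remote, any two centers of $Q$ and the cells below it are within distance $\sigma_Q/K$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (b), we obtain $\Sigma$ by doubling from $\delta/K^2$ until we pass $K^4\Delta$. Each center is a station with ladder $\Sigma$, every $\beta_Q$ is $\delta/K^2$, and no cell is remote.

Consider case (a). For each edge $(u,v)$, join $b(u)$ and $b(v)$ by an edge of weight $h(u)+l(u,v)+h(v)$. Compute a minimum spanning forest of this graph on $R$, sort its edges, and merge clusters along them as in Kruskal's algorithm. This takes $O(m+|R|\log n)$ time. Every cluster $Y$ that gets merged is a station, and $\omega(Y)$ is the weight of the edge that merges it. Each center also forms an extra singleton station with $\omega(Y)=\delta$.

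The ladder of $Y$ is the part of $\Sigma$ in $[\omega(Y)/K^6,\,n^2K^9\omega(Y)]$. The list $\Sigma$ starts at the least point of the union of these intervals, and the successor of $x$ is the least point $\ge2x$ in the union. So each ladder is a doubling sequence that comes within a factor $2$ of both ends of its interval.

Let $\omega_Q$ be the least $\omega\ge\delta$ such that forest edges of weight at most $\omega$ connect all centers of $Q$ and the cells below it. Then $\omega_Q\le3K^2\sigma_Q$, and $\omega_Q$ is monotone along $\prec$. We compute it by lowest common ancestor queries in the merge forest, one for each edge connecting $Q^+$, followed by a pass over $\prec$ in topological order. Mark $Q$ as remote if $\sigma_Q\ge Kn\omega_Q$. This gives (L3). Let $\beta_Q$ be the largest element of $\Sigma$ that is at most $\omega_Q/K^5$. This gives (L1). Since $\omega_Q=\omega(Y)$ for some station $Y$, we also have $\beta_Q>\omega_Q/(2K^5)$.

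If $Q$ and the cells below it have just one center, let $Y(Q,u)$ be its extra station. Otherwise, let it be the cluster of $b(u)$ under the forest edges of weight at most $\beta_Q/n$. In both cases, $Y=Y(Q,u)$ has diameter at most $\beta_Q$, and $\beta_Q/n<\omega(Y)\le\omega_Q$. So its ladder contains $\beta_Q$. If $Q$ is not remote, then $K^2\sigma_Q<K^3n\omega_Q<2K^8n^2\omega(Y)$. This gives (L2).

To find all $Y(Q,u)$, bucket the pairs $(Q,u)$ by the rank of $\omega_Q$ and replay the merges, relabeling the smaller cluster each time. Only $O(|R|)$ numbers have to be multiplied by $n$. The total time is $O(m+n+|R|\log n)=O(N)$.
\end{proof}

A number is \emph{located} if we hold a pointer to the largest element of $\Sigma$ not exceeding it. From a located $x$, we can locate $y$ in $O(1+|\log(y/x)|)$ time by walking along $\Sigma$. For a cell that is not remote, let $\hs_Q$ be the largest element of $\Sigma$ that is at most $\sigma_Q/8$. By (L1) and (L2), it lies in the ladders of all $Y(Q,u)$, and
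\[
\sigma_Q/16<\hs_Q\le\sigma_Q/8.
\]
We cannot afford to find all $\hs_Q$ in advance.

\subsection{Timers}

The oracle runs a simulated clock $t$, which jumps from one event to the next. Each station has a bound $U(Y)$, initially $\infty$. To \emph{post} $x$ to $Y$ is to set $U(Y)\gets\min\{U(Y),x\}$. A post is \emph{legal} if $d(c)\le x$ for some $c\in Y$. We will make only legal posts. In case (b), they will also satisfy $x\le t+K^4\Delta$.

For each $\eta$ in the ladder of $Y$ there is a \emph{timer} $(Y,\eta)$, which runs at most once. If it \emph{starts} at time $t_0$, it \emph{beats} at times $t_0+\eta,\dots,t_0+100\eta$, and it \emph{expires} at the last beat. Other objects can wait for these events by joining a list kept by the timer.

\begin{lemma}\label{lem:timers}
With $O(1)$ time per post and $O(n)$ additional time, we can ensure the following.
\begin{enumerate}[label=(T\arabic*),nosep]
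\item If $(Y,\eta)$ has started, then $U(Y)\le t+18\eta$.
\item Until $(Y,\eta)$ starts, $U(Y)\ge t+16\eta$.
\item Let $\eta\ge\beta_Q$. If $(Y(Q,u),\eta)$ has started, then $d(b(u))\le t+19\eta$. It expires no earlier than time $d(b(u))+81\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
The timers of a station start in decreasing order of $\eta$. After each post and each beat at $Y$, we start the next timer as long as it satisfies $U(Y)\le t+18\eta$. In case (b), the first post starts the top timer. In case (a), stations wait to start their top timers in a Fibonacci heap with key $U(Y)-18\eta$. This gives (T1), and (T2) for top timers.

Once $(Y,2\eta)$ starts, we have $U(Y)\le t+36\eta$. From then on, the condition for $(Y,\eta)$ is tested every $2\eta$ time units, and it holds by the ninth beat. This gives (T2) for the largest unstarted timer, and hence for the smaller ones. For (T3), legality and (L2) give $d(b(u))\le U(Y)+\beta_Q\le t_0+19\eta$ at the starting time $t_0$.

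We keep the upcoming beats in one first-in-first-out queue per element of $\Sigma$, and the heads of the queues in a heap. There are $O(|R|S)$ events. Each costs $O(S)$, so the total is $O(|R|k)=O(n)$.
\end{proof}

\section{Scheduling the Cells}\label{sec:schedule}

\subsection{The Algorithm}

Every cell is initially \emph{dormant}. It may later become either \emph{ticking} or \emph{flat}, and it then stays so. A ticking cell knows $\hs_Q$ and is served at regular intervals. A flat cell has learned that all its centers are reached soon. It is served only twice, after which it is also called \emph{closed}.

A ticking cell needs its offers $\Omega(\sigma_Q)$ ahead of time. So the dormant cells above it must be warned to wake up that much earlier. To limit the number of warnings per cell, we group the cells by size.

\paragraph{Classes and Periods.} Let $\kappa_0=\gamma$ and $\kappa_{i+1}=2^{\kappa_i}$. The \emph{class} of $Q$ is the largest $i$ with $\kappa_i\le\max\{|Q|,\gamma\}$, so it lies in $\{0,\dots,r\}$. Let $\mu_i(Q)$ be a cell of largest scale among the non-remote cells of class at least $i$ below $Q$, if there is one. Let $\zeta_Q=K^4|Q|^2\sigma_Q$. We precompute all of these in $O(rN)$ time.

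A dormant cell has a \emph{level}, initially $\infty$, which only decreases. The \emph{period} of a cell is
\[
\eta_Q=\begin{cases}
\beta_Q&\text{if $Q$ is dormant at level $\infty$},\\
\max\{\beta_Q,\hs_{\mu_i(Q)}\}&\text{if $Q$ is dormant at level $i<\infty$},\\
\hs_Q&\text{if $Q$ is ticking}.
\end{cases}
\]
Only non-remote cells will get a finite level or become ticking, so $\eta_Q$ is in the ladder of each $Y(Q,u)$. A dormant cell has $\eta_Q\le\sigma_Q/(8K)$.

\paragraph{Filing and Flushing.} To \emph{file} an offer $(v,x)$, we store it at the home $Q$ of $v$ and post $x+g(v)$ to $Y(Q,v)$. If $Q$ is dormant or ticking, the \emph{timer of the offer} is $(Y(Q,v),\eta_Q)$, and the offer is \emph{due} if this timer has started. In a flat cell all offers are due.

To \emph{flush} $Q$, we remove its due offers and discard those outside the window $[t-K^3\sigma_Q,\,t+K^3\sigma_Q)$. If any remain, we pass them with this window to the next oracle of $Q$ in cyclic order. For each report $(u,y)$ and each edge $(u,w)$ of $H$, we file $(w,y+l(u,w))$.

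\paragraph{Queries.} Given a query, we run the clock to $\tau-32\Delta$, file the offers, and run the clock to $\tau+4\Delta$. We report all offers filed during this query, filtered as in Section~\ref{sec:window}. While the clock runs, we apply the following rules one at a time. The clock moves only when none of them has anything left to do at the current time.
\begin{enumerate}[label=(R\arabic*)]
\item If a dormant cell $Q$ has a due offer, call \textsc{Wake}$(Q)$ from Algorithm~\ref{alg:wake}.
\item When the timer of an offer stored in a ticking cell $Q$ beats, flush $Q$, unless its last flush was less than $\hs_Q$ ago.
\item Let $Q$ become flat at time $t_Q$. Post $t_Q+\sigma_Q/64$ to $Y(Q,u)$ for all $u\in Q^+$, and wait until all timers $(Y(Q,u),\beta_Q)$ have expired.

Then call \textsc{Wake} on each lower neighbor that is still dormant. For each ticking lower neighbor $Q'$ and each contact $u$ between $Q'$ and $Q$, post $t$ to $Y(Q',u)$. Wait until all these timers $(Y(Q',u),\hs_{Q'})$ have expired and all flat lower neighbors are closed.

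Finally, flush $Q$ and close it.
\end{enumerate}

\begin{algorithm}[H]
\caption{Changing the state of a dormant cell}\label{alg:wake}
\begin{algorithmic}[1]
\Procedure{Wake}{$Q$} \Comment{given $u_0\in Q^+$ with $d(b(u_0))\le t+\sigma_Q/128$}
  \If{$Q$ is not remote}
    \For{$u\in Q^+$, in the order of a graph search from $u_0$}
      \State Post $t+4K^2\sigma_Q$ to $Y(Q,u)$.\label{ln:post}
      \If{$U(Y(Q,u))>t+\sigma_Q/128$} \textsc{Tick}$(Q)$ and \Return.\label{ln:test}
      \EndIf
    \EndFor
  \EndIf
  \State Call \textsc{Wake} on each upper neighbor of $Q$ that is still dormant.\label{ln:up}
  \State Make $Q$ flat and flush it.
\EndProcedure
\Procedure{Tick}{$Q$} \Comment{some center of $Q$ has $d\le t+\zeta_Q/(2K)$}
  \State Call \textsc{Warn}$(Q',Q)$ for each upper neighbor $Q'$ of $Q$.
  \State Make $Q$ ticking and flush it.
\EndProcedure
\Procedure{Warn}{$Q',Q$}
  \State $i\gets$ the class of $Q$.
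  \If{$Q'$ is not dormant, or its level is at most $i$} \Return.\label{ln:skip}
  \EndIf
  \If{$Q'$ is remote or $\sigma_{Q'}\ge\zeta_Q$} \textsc{Wake}$(Q')$ and \Return.\label{ln:wake}
  \EndIf
  \If{$\zeta_{Q'}\ge2\zeta_Q$} \textsc{Tick}$(Q')$ and \Return.\label{ln:tick}
  \EndIf
  \State Call \textsc{Warn}$(Q'',Q)$ for each upper neighbor $Q''$ of $Q'$.
  \If{an offer in $Q'$ would be due at level $i$} \textsc{Wake}$(Q')$.\label{ln:level}
  \Else{} set the level of $Q'$ to $i$.
  \EndIf
\EndProcedure
\end{algorithmic}
\end{algorithm}

The search in \textsc{Wake} uses the edges of weight at most $K^2\sigma_Q$ that connect $Q^+$. Each recursive call either goes to an upper neighbor or is the last action of its caller, so the calls terminate. Both \textsc{Wake} and \textsc{Tick} leave their cell non-dormant, and the flush at that moment is its \emph{first flush}. Since a cell changes only after its upper neighbors have been handled, we always have:
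\begin{equation}\label{eq:inv}
\parbox{0.85\textwidth}{If $Q'\prec Q$ and $Q$ is dormant at level $i$, then $Q'$ is dormant at level at least $i$, or ticking and of class at least $i$.}
\end{equation}

\subsection{Running Time}

A flat cell is flushed at most twice, and the flushes of a ticking cell are more than $\sigma_Q/16$ apart. So each of the $32K^3$ oracles of a cell receives disjoint, increasing windows. By delegation, all filed offers are valid. This gives (W1), and shows that filing makes legal posts. Every posted value is at most $t+K^4\Delta$, since $\sigma_Q\le3\Delta$ and all weights are at most $\Delta$.

\begin{lemma}\label{lem:promise}
All posts are legal, and the conditions in the comments of Algorithm~\ref{alg:wake} hold at every call. If $Q$ is flat, then all its centers have $d\le t_Q+\sigma_Q/64$, and it is closed by time $t_Q+\sigma_Q/4$.
\end{lemma}
\begin{proof}
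We use induction over the execution. Consider a call \textsc{Wake}$(Q)$. If $u$ passes line~\ref{ln:test}, then $d(b(u))\le t+\sigma_Q/128+\beta_Q\le t+\sigma_Q/64$. Each vertex after $u_0$ is adjacent to one that has passed, and their centers are within $3K^2\sigma_Q$. So line~\ref{ln:post} is legal, and the bound for flat cells holds when the loop completes. For a remote cell, the bound follows from (L3). This bound justifies the calls in line~\ref{ln:up}, with a contact as $u_0$, and the first posts in (R3). The condition of \textsc{Wake}$(Q)$ also implies that of \textsc{Tick}$(Q)$.

After the first wait in (R3), all centers of $Q$ have $d\le t$ by (T3). This justifies the other calls and posts of (R3). In (R1) and line~\ref{ln:level}, we take the vertex of the due offer as $u_0$. By (T3), its center has $d\le t+19\sigma/(8K)\le t+\sigma/128$, where $\sigma$ is the scale of the cell.

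It remains to check lines~\ref{ln:wake} and~\ref{ln:tick}. A call \textsc{Warn}$(Q',Q)$ is nested in a call \textsc{Wake}$(Q_0)$ with $Q_0$ below $Q'$. So if $Q'$ is remote, (L3) shows that all its centers have $d\le t+2\sigma_{Q'}/K$, which suffices. Otherwise, let $\zeta=\zeta_Q$. The call was reached through a chain $Q\prec Q_1\prec\dots\prec Q_j\prec Q'$ with $\zeta_{Q_a}<2\zeta$ for all $a$. For $Q_a$, the bound in \eqref{eq:spread} equals $4\sqrt{\sigma_{Q_a}\zeta_{Q_a}}\le4\sqrt{2\sigma_{Q_a}\zeta}$. The scales $\sigma_{Q_a}$ grow by factors of at least $K$ and are at most $2\zeta/K^4$, so these bounds sum to at most $16\zeta/K^2$. For $Q$ itself, the bound is at most $4\zeta/K^2$. Consecutive cells share a center. Hence the contact through which we reach $Q'$ has a center with
\[
d\le t+\frac{\zeta}{2K}+\frac{20\zeta}{K^2}\le t+\frac\zeta K.
\]
This is at most $t+\sigma_{Q'}/128$ in line~\ref{ln:wake}, and at most $t+\zeta_{Q'}/(2K)$ in line~\ref{ln:tick}.

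For the closing time, we use induction on the scale. By (T2), the first wait of (R3) ends by time $t_Q+\sigma_Q/64+100\beta_Q\le t_Q+\sigma_Q/32$. A lower neighbor $Q'$ delays $Q$ further by at most $100\hs_{Q'}$ if it is ticking, and by at most $\sigma_{Q'}/4$ if it is flat. These waits run simultaneously, and each is at most $13\sigma_Q/K$.
\end{proof}

\begin{lemma}\label{lem:time}
The scheduling takes $O(rN)$ time, and the instances of the cells have total size $O(N)$.
\end{lemma}
\begin{proof}
By (W3) for the oracles of the cells, $O(m+q)$ offers are filed. Each is passed to at most one oracle, which bounds the total size. Each offer changes its timer $O(r)$ times and takes part in at most $100$ beats under (R2).

For each cell, \textsc{Wake}, \textsc{Tick} and (R3) run at most once, and \textsc{Warn} gets past line~\ref{ln:skip} at most $r+1$ times. Apart from recursive calls and flushes, each run takes time linear in the number of vertices, edges, contacts and offers of the cell. It remains to pay for finding the values $\hs$.

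Suppose the test in line~\ref{ln:test} succeeds at $Y$, so that $\sigma_Q/128<U(Y)-t\le4K^2\sigma_Q$. By (L2) and (T2), the top timer of $Y$ has started. Let $(Y,\eta)$ be the last timer started. By (T1), $\eta>\sigma_Q/2304>\beta_Q$. So $\eta/2$ is in the ladder, and (T2) gives $8\eta\le4K^2\sigma_Q$. Thus $\eta=\Theta(\sigma_Q)$, and we find $\hs_Q$ in $O(1)$ time.

At the start of \textsc{Tick}$(Q)$, we locate $\zeta_Q$ from $\hs_Q$ in $O(\log 2|Q|)$ time. In line~\ref{ln:tick} we have $\sigma_{Q'}<\zeta_Q<\zeta_{Q'}$, so we find $\hs_{Q'}$ from $\zeta_Q$ in $O(\log2|Q'|)$ time.

Line~\ref{ln:level} needs $\hs_\mu$ for $\mu=\mu_i(Q')$. The cell $Q$ is a candidate for $\mu$, so $\mu$ exists and $\sigma_Q\le\sigma_\mu<\sigma_{Q'}<\zeta_Q$. We can therefore find $\hs_\mu$ from $\hs_Q$ in $O(\log2|Q|)=O(\kappa_i)=O(\gamma+|\mu|)$ time. We store the result, so this is paid at most once for each $\mu$. These costs sum to $O(N)$.
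\end{proof}

\subsection{Correctness}

\begin{lemma}\label{lem:correct}
The algorithm satisfies (W2).
\end{lemma}
\begin{proof}
Fix a query, and a tight path $P$ from one of its offers $(v_0,d(v_0))$ to a vertex $z$ with $d(z)<\tau+\Delta$. Suppose that $(z,d(z))$ is not filed during this query. Let $d^+=d+g$ and $d^-=d-g$. Both are non-decreasing along $P$. For every vertex $v$ with home $Q$,
\begin{equation}\label{eq:pm}
d^-(v)\le d(b(v))\qquad\text{and}\qquad d^+(v)<d^-(v)+4\sigma_Q.
\end{equation}

We follow a \emph{token}, which always sits on a stored offer $(v,d(v))$ with $v$ on $P$, starting at $v_0$. Suppose a flush of $Q$ at time $t$ passes this offer to an oracle. Let $(u,y)$ be the first edge of $P$ after $v$ that is not an edge of $Q$ or has $d(y)\ge t+K^3\sigma_Q$. Such an edge exists, since otherwise $(z,d(z))$ would be filed. By delegation, $(u,d(u))$ is reported, so $(y,d(y))$ is filed. The token moves to this offer and \emph{enters} the home of $y$.

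The \emph{lead} of the token at $v$ is $d^+(v)-t$. We prove two statements for each of its stays in a cell $Q$.
\begin{enumerate}[label=(I\arabic*),nosep]
\item On entry, $Q$ is not closed. The lead is at least $16\eta_Q$ if $Q$ is dormant, and at least $\sigma_Q$ otherwise.
\item The token is not discarded. Up to and including the first flush of $Q$, its lead is at least $16$ times the period that $Q$ has as a dormant cell. Afterwards, its lead is at least $\sigma_Q/2$.
\end{enumerate}
Then the lead is always positive. This is a contradiction, since the clock reaches $\tau+4\Delta>d^+(z)$.

\emph{(I1) implies (I2).} The value $d^+(v)$ has been posted to $Y(Q,v)$. So by (T2), the lead is at least $16\eta_Q$ until the offer is due. In a dormant cell, the clock does not move while the offer is due, and the level is lowered only if the offer is not due at the new level. This proves the bound up to the first flush.

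If the token is in a ticking cell after its first flush, then its lead is at least $\sigma_Q$ up to the moment when the offer becomes due, by (I1) and $16\hs_Q>\sigma_Q$. By (T3) and \eqref{eq:pm}, its timer expires after time $d(b(v))+5\sigma_Q>d^+(v)$. So it has at least two more beats, and (R2) flushes the offer within $2\hs_Q\le\sigma_Q/4$ time. The first flush of a flat cell removes all its offers. If the token enters later, it is flushed within $\sigma_Q/4$ time by Lemma~\ref{lem:promise}.

When the token is flushed, its positive lead gives $d(v)>t-2\sigma_Q$. By (T3) or Lemma~\ref{lem:promise}, $d(b(v))\le t+3\sigma_Q$, so $d(v)<t+5\sigma_Q$. Thus the offer lies in the window and is not discarded.

\emph{(I2) implies (I1) for the next stay.} Call an entry at a vertex $y$ with home $Q'$ \emph{early} if the lead exceeds $5\sigma_{Q'}$. If $Q'$ is flat, then $d^+(y)<t+5\sigma_{Q'}$ by Lemma~\ref{lem:promise} and \eqref{eq:pm}. So an early entry is never into a flat cell, and it satisfies (I1). The entry at $v_0$ is early, since its lead is at least $32\Delta$.

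Now let the token move from $v$ in $Q$, over the edge $(u,y)$, to $Q'$. Write $\sigma=\sigma_Q$ and $\sigma'=\sigma_{Q'}$. If $(u,y)$ is an edge of $Q$, the new lead is at least $K^3\sigma>K\sigma'$, so the entry is early. If $l(u,y)>K\max\{\sigma,\sigma'\}$, the lead grows by at least $l(u,y)-g(v)>5\sigma'$, so the entry is again early. Otherwise, \eqref{eq:inside} rules out $\sigma/K<\sigma'<K\sigma$, and two cases remain.

\emph{Case 1: $Q'\prec Q$.} The move does not decrease the lead. If this is not the first flush of $Q$, the lead is at least $\sigma/2>5\sigma'$, so the entry is early. Otherwise, let $i$ and $\eta$ be the level and period of $Q$ just before it stopped being dormant. The lead is at least $16\eta$. By \eqref{eq:inv}, $Q'$ is dormant at level at least $i$, or ticking and of class at least $i$. In both cases $\eta_{Q'}\le\eta$, by (L1) and the definition of $\mu_i$. So the lead is at least $16\eta_{Q'}$, which exceeds $\sigma'$ if $Q'$ is ticking.

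\emph{Case 2: $Q\prec Q'$, with contact $u$.} Since $d^-(y)\ge d^-(v)$, the lead grows by at least $2(g(y)-g(v))\ge2\sigma'-4\sigma\ge\sigma'$. It remains to see that $Q'$ is not closed. By (R3), $Q'$ can close only after the first flush of $Q$. If $Q$ is flat, $Q'$ also waits for its second flush. If $Q$ is ticking, then by \eqref{eq:pm},
\[
t<d^+(v)<d^-(v)+4\sigma\le d^-(u)+4\sigma\le d(b(u))+4\sigma.
\]
So by (T3), the timer $(Y(Q,u),\hs_Q)$ has not expired, and $Q'$ cannot close before it does.
\end{proof}

Lemmas~\ref{lem:h}, \ref{lem:time} and~\ref{lem:correct} give an oracle that uses $O(rN)$ time and easier instances of total size $O(N)$. This proves Theorem~\ref{thm:reduce}, and with it Theorem~\ref{thm:main}.

\end{document}
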